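\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=.9in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Af}{\mathfrak{A}}
\newcommand{\Ff}{\mathfrak{F}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Rc}{\mathcal{R}}
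\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\dG}{d\Gamma}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[The hierarchy for infinitely extended quantum gases]{Global Well-Posedness of the Hierarchy for Infinitely Extended Quantum Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The time evolution of an infinite quantum spin system was constructed in the 1960s, and that of an infinite classical gas in three dimensions by Caglioti, Marchioro, and Pulvirenti \cite{CMP}. For a quantum gas of positive density in the continuum, the corresponding problem has remained open unless the interaction is given an ultraviolet cutoff. In this article, we solve it for bosons and fermions in dimensions $d\leq 3$ with a superstable Schwartz pair potential. Every locally normal state whose reduced density matrices have bounded derivatives of all orders has a unique global evolution in the same class, and this evolution is the thermodynamic limit of the Schr\"odinger dynamics. No smallness, clustering, or closeness to equilibrium is assumed. The proof uses an iterated Duhamel expansion, as does that of Rosenzweig and Staffilani \cite{RS} for the spectral hierarchy of wave turbulence. The main new ingredient is an a priori bound on momenta and local densities, obtained from a Lyapunov function on the $N$-body phase space.
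\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A gas of $N$ identical quantum particles in $\R^d$ evolves according to the Hamiltonian
\begin{equation}\label{eq:H}
H_N=-\frac12\sum_{j=1}^N\Delta_{y_j}+\sum_{j<k}V(y_j-y_k).
\end{equation}
Nonequilibrium statistical mechanics is concerned with the limit in which $N$ and the occupied volume tend to infinity at fixed density. The first question about this limit is whether it has a dynamics. If the initial states converge locally, do the states at time $t$ converge, and is their limit determined by the limiting initial state? The difficulty is that the total energy is infinite. Conservation laws alone do not prevent it from concentrating on a few particles, which could then arrive from arbitrarily far away in finite time.

For classical particles away from equilibrium, the question was answered by Lanford \cite{Lanford} for $d=1$, by Fritz and Dobrushin \cite{FD} for $d=2$, and by Caglioti, Marchioro, and Pulvirenti \cite{CMP} for $d=3$ and bounded potentials. The role of the dimension is easy to see. A ball of radius $R$ contains energy of order $R^d$, enough to give one particle the speed $R^{d/2}$. For $d\leq 2$, that particle needs at least a time of order one to cross the ball, and local energy estimates close. For $d=3$ they do not, and \cite{CMP} supplements them with a time average of the force on a fast particle.

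On the quantum side, the infinite-volume dynamics of spin systems goes back to Robinson \cite{Robinson} and to Lieb and Robinson \cite{LR}. Lattice bosons, whose interaction is unbounded, have been treated much more recently \cite{KS,YL,DLL}. The continuum has unbounded velocities as well as unbounded densities; see \cite[Section 6.3]{BR} for a classical discussion of the problem. For fermions, an infinite-volume dynamics is known after an ultraviolet regularization of the interaction, by work of Narnhofer and Thirring \cite{NT}, Gebert, Nachtergaele, Reschke, and Sims \cite{GNRS}, and Hinrichs, Lemm, and Siebert \cite{HLS}. The estimates degenerate when the regularization is removed. For the true Hamiltonian \eqref{eq:H}, Buchholz \cite{Buchholz} (bosons) and Siebert \cite{Siebert} (fermions) have constructed automorphisms of enlarged observable algebras. Their arguments proceed at fixed particle number and do not decide whether local expectations converge at positive density. To our knowledge, the questions above have been open for \eqref{eq:H} in every dimension.

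\subsection{The local hierarchy}
Formally, the reduced density matrices $\gamma^{(m)}$ of the infinite gas solve the BBGKY hierarchy
\begin{equation}\label{eq:BBGKY}
i\partial_t\gamma^{(m)}=[H_m,\gamma^{(m)}]+\sum_{j=1}^m\Tr_{m+1}\big[V(y_j-y_{m+1}),\gamma^{(m+1)}\big],\qquad m\in\N .
\end{equation}
Rosenzweig and Staffilani \cite{RS}, drawing on work of Chen and Pavlovi\'c \cite{CP}, proved local well-posedness for an infinite linear system of a similar shape, the spectral hierarchy of wave turbulence. They measure each component in a supremum norm with momentum weights, and they bound the coupling by freezing all variables except those that interact. They then iterate Duhamel's formula, so that the volume of the time simplex absorbs the number of terms. Supremum norms require no spatial decay, which makes this scheme a natural one at positive density.

We cannot iterate \eqref{eq:BBGKY} as it stands. A cluster of $m$ particles exerts forces of order $m$, and we have no bound of size $C^m$ for $e^{-itH_m}$ in such norms. We therefore index the hierarchy by regions of space. The restrictions of a state $\om_t$ to bounded boxes $\La$ should satisfy
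\begin{equation}\label{eq:hier}
\frac{d}{dt}\om_t(A)=i\,\om_t([H,A])\qquad\text{for every bounded observable $A$ localized in $\La$},
\end{equation}
where $H=\bigoplus_N H_N$. We call \eqref{eq:hier} the \emph{local hierarchy}. It is again an infinite linear system, since the equation for each box involves the state in larger boxes.

\subsection{Informal account of main results}
The precise statement is Theorem \ref{thm:main} below.

\begin{thm}[Informal main theorem]
Let $d\leq3$ and let $V$ be a superstable Schwartz potential. Consider a state of infinitely many bosons or fermions whose reduced density matrices are bounded together with all their derivatives. Then \eqref{eq:hier} has a unique global solution in this class. The solution in a box depends, up to a rapidly decaying error, only on the initial state in a box twice as large. It is the thermodynamic limit of the dynamics generated by \eqref{eq:H}.
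\end{thm}

Admissible initial states include the free Fermi sea, the ideal Bose and Fermi gases at any temperature and density, and coherent states whose wave function has bounded derivatives of all orders. The theorem thus covers the evolution after a sudden switching on of the interaction.

\begin{remark}
We construct a flow on states. We do not assert that it comes from automorphisms of the quasi-local algebra. Singular potentials, slowly decaying potentials, and dimensions $d\geq4$ are not treated.
\end{remark}

\subsection{Comments on the proof}
The proof has four ingredients:
\begin{enumerate}[(i)]
\item weighted supremum bounds for correlation functions on phase space;
\item a tensorized commutator estimate;
\item a Lyapunov function which controls fast particles;
\item an iterated Duhamel expansion.
\end{enumerate}
Items (i), (ii), and (iv) have loose counterparts in \cite{RS}.

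For (i), we pass to Husimi functions, which turn a quantum state into a random classical configuration. In (ii), we freeze all but one or two particles to show that this configuration follows a classical dynamics, up to second-order errors resembling an It\^o correction. The estimate is a form of the sharp G\aa rding inequality for anti-Wick quantization (see \cite{Lerner}). A first-order error would destroy energy conservation. We avoid it by choosing the coherent states so that $V$ has an exact anti-Wick symbol.

Most of the work is in (iii). We use local energies at a scale $R$, as in \cite{FD}, and the observation from \cite{CMP} that a fast particle leaves dense regions quickly. Trajectories are unavailable, so we encode this observation in a functional which measures the energy lying ahead of the particle. It is similar in spirit to Glimm's interaction potential \cite{Glimm}. Particles which travel together are not seen by this functional, and we treat them by a cancellation between action and reaction. The result is that energy $R^{3+2\delta}$ in each ball of radius $R$ does not produce speeds above $R$. The positive exponent $\delta$ is what allows us to dispense with any concentration hypothesis on the initial state.

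For (iv), the a priori bounds let us replace $H$ by a sum of bounded local terms. Truncations of this kind are standard for lattice bosons \cite{KS,DLL}. We then iterate Duhamel's formula, organizing the terms as Lieb and Robinson do \cite{LR}. At distance $L$ the factorial from the time simplex beats the size of the truncated terms, which is a small power of $L$.

\subsection{Organization of article}
Section \ref{sec:MR} states the main theorem. Section \ref{sec:Hus} contains ingredients (i) and (ii), and Section \ref{sec:AP} proves the a priori estimate. Section \ref{sec:WP} proves the main theorem. Section \ref{sec:Hom} records its consequences for translation-invariant states.

\subsection{Notation}
We write $\jp{x}=(1+|x|^2)^{1/2}$, $D=-i\nabla$, and $\La_L=[-L,L]^d$. The letter $Q$ denotes a cube of the partition $\{a+[0,1)^d\}_{a\in\Z^d}$, and $N_Q$ is the number of particles in it. A configuration is $Z=(z_1,\dots,z_N)$ with $z_j=(x_j,p_j)$, and $x_{jk}=x_j-x_k$. Superscripts $l=1,\dots,d$ denote Cartesian components. Constants in $\lesssim$ and $\sim$ may depend on $V$, on the time interval, on the exponents appearing in the statement, and on a bounded set of initial states when one has been fixed. They never depend on $N$ or on the scales $R,L,M$.

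\section{Main results}\label{sec:MR}
Throughout, $d\in\{1,2,3\}$ and $V\in\Sc(\R^d)$ is real and even. We assume that $V$ is \emph{superstable} \cite{Ruelle}: there are $a_0>0$ and $b_0\geq0$ such that
\begin{equation}\label{eq:ss}
\sum_{j<k}V(x_{jk})\geq a_0\sum_Q N_Q^2-b_0N
\end{equation}
for all $N$ and all $x_1,\dots,x_N$. This holds if $V\geq0$ and $V(0)>0$, and it allows $V$ to have an attractive part.

Let $\Ff(\La)$ be the bosonic or fermionic Fock space over $L^2(\La)$. Let $\Af(\La)$ be the algebra of bounded operators on $\Ff(\La)$ which commute with the particle number $N_\La$. The factorization of Fock space gives $\Af(\La)\subset\Af(\La')$ for $\La\subset\La'$. For either statistics, the algebras of disjoint regions commute.

A \emph{state} $\om$ is a consistent family of normal states on the algebras $\Af(\La)$, $\La$ bounded. We write $\|\om-\om'\|_\La$ for the norm of $\om-\om'$ on $\Af(\La)$, which is the trace distance of the local density matrices. A state is \emph{finite} if it is given by one density matrix on $\Ff(\R^d)$ commuting with $N$.

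We call $\om$ \emph{regular} if every $N_\La$ has finite moments and the kernels
\[
\gamma^{(m)}(y_1,\dots,y_m;y_1',\dots,y_m')=\om\big(a^*(y_1')\cdots a^*(y_m')a(y_m)\cdots a(y_1)\big)
\]
satisfy
\begin{equation}\label{eq:norm}
|\om|_k\coloneqq\max_{1\leq m\leq k}\ \max_{|\alpha|\leq k}\|\partial^\alpha\gamma^{(m)}\|_{L^\infty(\R^{2dm})}<\infty,\qquad\forall k\in\N .
\end{equation}
No rate of growth in $k$ is imposed. A set of states is \emph{bounded} if each $|\cdot|_k$ is bounded on it. By Wick's theorem, a gauge-invariant quasi-free state is regular as soon as $\gamma^{(1)}$ has bounded derivatives of all orders.

We now define the right-hand side of \eqref{eq:hier}. Let $A\in\Af(\La)$, and let $\zeta\in C_c^\infty(\R^d)$ be real and equal to $1$ within distance $1$ of $\La$. Let $V_\La$ be the sum of the interactions of all pairs with at least one particle in $\La$. Set
\begin{equation}\label{eq:comm}
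\om([H,A])\coloneqq\om([B,A]),\qquad B=\tfrac12\dG(\zeta D^2\zeta)+V_\La .
\end{equation}
For regular $\om$, the quantity $\|B\|_\om\coloneqq\om(B^*B)^{1/2}$ is finite. Hence \eqref{eq:comm} makes sense as a quadratic form and is bounded by $2\|B\|_\om\|A\|$. We check in Remark \ref{rem:indep} that it does not depend on $\La$ or $\zeta$.

A \emph{regular solution} is a family of states $(\om_t)_{t\in\R}$, bounded on bounded time intervals, such that $t\mapsto\om_t(A)$ is $C^1$ and satisfies \eqref{eq:hier} for every local observable $A$.

\begin{thm}\label{thm:main}
Under the above assumptions, the following hold for bosons and for fermions.
\begin{enumerate}[(a)]
\item For every regular state $\om$, there is a unique regular solution $\om_t=S_t\om$ of \eqref{eq:hier} with $\om_0=\om$. Its reduced density matrices solve \eqref{eq:BBGKY} classically.
\item Let $\Bc$ be a bounded set of states and $T>0$. Then $\{S_t\om:\om\in\Bc,\ |t|\leq T\}$ is bounded. For every $q$ there is $C=C(\Bc,T,q,V)$ such that
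\begin{equation}\label{eq:stab}
\sup_{|t|\leq T}\|S_t\om-S_t\om'\|_{\La_L}\leq\|\om-\om'\|_{\La_{2L}}+CL^{-q},\qquad\forall\,\om,\om'\in\Bc,\ L\geq1 .
\end{equation}
\item If a regular state is given by a density matrix $\rho$ on $\Ff(\R^d)$, then $S_t\rho=e^{-itH}\rho e^{itH}$. If $(\rho_n)$ is a bounded sequence of such states and $\|\rho_n-\om\|_\La\to0$ for every bounded $\La$, then $\om$ is regular and
\begin{equation}\label{eq:TL}
\lim_{n\to\infty}\ \sup_{|t|\leq T}\|e^{-itH}\rho_ne^{itH}-S_t\om\|_\La=0
\end{equation}
for every $T$ and every bounded $\La$.
\end{enumerate}
\end{thm}

\begin{remark}\label{rem:loc}
Every regular state is a limit as in (c). Fix $\zeta\in C_c^\infty(\La_3)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $\La_2$, and put $\zeta_L=\zeta(\cdot/L)$. Apply to $\om|_{\La_{3L}}$ the second quantization of the isometry $f\mapsto\zeta_Lf\oplus(1-\zeta_L^2)^{1/2}f$, and trace out the second factor. This standard localization \cite{Lewin} gives a finite state $\om^{L}$, supported in $\La_{3L}$, with reduced density matrices $\zeta_L^{\otimes m}\gamma^{(m)}\zeta_L^{\otimes m}$. It agrees with $\om$ on $\Af(\La_{2L})$, and $|\om^L|_k\lesssim|\om|_k$ for $L\geq1$.
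\end{remark}

\begin{remark}
For fermions, \eqref{eq:BBGKY} is \eqref{eq:hier} tested against number-conserving monomials in the operators $a(f),a^*(f)$ with $f\in C_c^\infty$. These are bounded, and those localized in a box $\La$ span a $\sigma$-weakly dense subalgebra of $\Af(\La)$. The two hierarchies are then equivalent for bounded families of states, and (a) gives uniqueness for \eqref{eq:BBGKY} in that class. For bosons, the $\gamma^{(m)}$ need not determine the state, which is one reason to work with \eqref{eq:hier}.
\end{remark}

Complex conjugation reverses time, so we only consider $t\in[0,T]$ in the proofs.

\section{The Husimi functions}\label{sec:Hus}

\subsection{Moments}
A \emph{window} is a real even function $g\in\Sc(\R^d)$ with $\|g\|_{L^2}=1$. For $z=(x,p)$, let
\[
g_z(y)=g(y-x)e^{ip\cdot y},\qquad \Tc f(z)=(2\pi)^{-d/2}\langle g_z,f\rangle .
\]
The map $\Tc:L^2(\R^d)\to L^2(\R^{2d})$ is an isometry. We use the same symbols for tensor powers, and we write $\Op(\Phi)=\Tc^*\Phi\Tc$.

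A normalized $\psi\in L^2(\R^{dN})$ defines a random configuration with density $|\Tc\psi|^2$. By taking mixtures, so does every finite state. We write $\Pb$ and $\E$ for the law and the expectation. The correlation functions of this configuration are
\[
f^{(m)}(z_1,\dots,z_m)=(2\pi)^{-dm}\big\langle g_{z_1}\otimes\cdots\otimes g_{z_m},\gamma^{(m)}g_{z_1}\otimes\cdots\otimes g_{z_m}\big\rangle .
\]
Put
\[
X_Q=\sum_{j:\,x_j\in Q}\jp{p_j},\qquad X=\max_QX_Q .
\]

\begin{lemma}\label{lem:mom}
Fix a window. For every $k$ there is $k'$ such that every finite state satisfies
\[
\sup_Q\E X_Q^k\lesssim|\om|_{k'},\qquad |\om|_k\lesssim\sup_Q\E X_Q^{k'} .
\]
If the state is supported in $\La_{3L}$, $L\geq1$, then also $\E X^k\lesssim L^d|\om|_{k'}$.
\end{lemma}
\begin{proof}
Integration by parts gives the weighted supremum bound
\[
f^{(m)}(z_1,\dots,z_m)\lesssim|\om|_{k'}\prod_{j=1}^m\jp{p_j}^{-k-4},\qquad m\leq k .
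\]
Expanding the power, $\E X_Q^k$ is bounded by a finite sum of integrals of $f^{(m)}\prod_j\jp{p_j}^k$ over $(Q\times\R^d)^m$. This proves the first inequality. For a state supported in $\La_{3L}$, the bound on $f^{(m)}$ gains the factor $\jp{\operatorname{dist}(x_1,\La_{3L})}^{-4}$. Summing over $Q$ proves the last inequality.

For the converse, write $\gamma^{(m)}=\sum_n|\psi_n\rangle\langle\psi_n|$ and $\psi_n=\Tc^*\Tc\psi_n$. For $|\alpha|\leq k$ we have $|\partial^\alpha g_z(y)|\lesssim\jp{p}^k\jp{x-y}^{-4}$. By the Cauchy--Schwarz and H\"older inequalities,
\begin{align*}
\sum_n|\partial^\alpha\psi_n(y_1,\dots,y_m)|^2&\lesssim\int f^{(m)}\prod_{j=1}^m\jp{p_j}^{2k+4}\jp{x_j-y_j}^{-4}dz_j\\
&\lesssim\E\prod_{j=1}^m\sum_Q\jp{\operatorname{dist}(y_j,Q)}^{-4}X_Q^{2k+4}\lesssim\sup_Q\E X_Q^{m(2k+4)} .
\end{align*}
Another application of Cauchy--Schwarz bounds the derivatives of $\gamma^{(m)}$.
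\end{proof}

\subsection{Choice of the window}
The operator $\Op(W(x_1-x_2))$ is multiplication by $(W*g^2*g^2)(y_1-y_2)$. We choose $g$ so that this relation can be inverted.

\begin{lemma}\label{lem:win}
There are a window $g$ and a real even $W\in\Sc(\R^d)$ such that $V=W*g^2*g^2$ and
\begin{equation}\label{eq:ssW}
\sum_{j,k}m_jm_kW(x_{jk})\geq a_0\sum_Q\Big(\sum_{j:\,x_j\in Q}m_j\Big)^2
\end{equation}
for all finite families of points $x_j$ and weights $m_j\geq0$.
\end{lemma}
\begin{proof}
Choose positive integers $\kappa_n\to\infty$ so slowly that, for large $n$,
\[
|\partial^\alpha\widehat V(\eta)|\leq2^{-n\kappa_n^2}\qquad\text{whenever }|\eta|\geq2^{n-1},\ |\alpha|\leq\kappa_n .
\]
Let $g_1$ be the $L^2$-normalization of the Schwartz function $\sum_{n\geq1}2^{-n\kappa_n}e^{-4^n|y|^2}$. The Fourier transform $\varphi$ of $g_1^2$, normalized by $\varphi(0)=1$, is a positive combination of Gaussians. It is therefore positive and radially decreasing. Its derivatives are bounded, and $\varphi(\eta)\gtrsim2^{-2n\kappa_n-dn}$ for $|\eta|\leq2^n$. Thus $\varphi^{-k}\partial^\alpha\widehat V$ decays rapidly for all $k$ and $\alpha$.

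For $0<\sigma\leq1$, set $g=\sigma^{-d/2}g_1(\cdot/\sigma)$ and $\widehat W(\eta)=\widehat V(\eta)\varphi(\sigma\eta)^{-2}$. Since $\varphi(\sigma\eta)\geq\varphi(\eta)$, we have $W\in\Sc$, and $W\to V$ in $\Sc$ as $\sigma\to0$.

Apply \eqref{eq:ss} with $x_j$ repeated $\lfloor\tau m_j\rfloor$ times and let $\tau\to\infty$. This gives \eqref{eq:ssW} for $V$ with constant $2a_0$. By Young's inequality on $\Z^d$, replacing $V$ by $W$ changes the constant by at most $C\sup_x\jp{x}^4|W-V|(x)$. It remains to take $\sigma$ small.
\end{proof}

We use this window until the end of Section \ref{sec:AP}. For a configuration $Z$, define
\begin{equation}\label{eq:defs}
n_j=\sum_k\jp{x_{jk}}^{-8},\qquad U_j=\sum_kW(x_{jk}),\qquad \varepsilon_j=|p_j|^2+U_j,\qquad e_j=|p_j|^2+n_j .
\end{equation}
The sums include $k=j$, so $n_j\geq1$. Also $|U_j|\lesssim n_j$.

\begin{lemma}\label{lem:wss}
Let $v>0$ satisfy $v(x)\leq C_0\jp{x-y}^6v(y)$ and $|\nabla v|\leq\theta v$. If $\theta$ is small enough in terms of $C_0$ and $W$, then every configuration satisfies
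\[
\sum_jv(x_j)U_j\sim\sum_jv(x_j)n_j .
\]
\end{lemma}
\begin{proof}
Only the lower bound needs proof. Put $m_j=v(x_j)^{1/2}$. Then $m_j\lesssim\jp{x_{jk}}^3m_k$ and $|m_k-m_j|\lesssim\theta m_j\jp{x_{jk}}^4$. By Young's inequality and \eqref{eq:ssW},
\[
\sum_jm_j^2n_j\lesssim\sum_{j,k}m_jm_k\jp{x_{jk}}^{-5}\lesssim\sum_{j,k}m_jm_kW(x_{jk})\leq\sum_jm_j^2U_j+C\theta\sum_jm_j^2n_j .
\]
For small $\theta$ the last term is absorbed on the left.
\end{proof}

\subsection{Tensorized commutator estimate}
The classical Liouville operator for the potential $W$ is
\[
\Lc=\sum_jp_j\cdot\nabla_{x_j}-\sum_{j,k}\nabla W(x_{jk})\cdot\nabla_{p_j} .
\]
Fix $R\geq1$. A \emph{displacement} is a vector $\xi\in\R^{2dN}$ with $|\xi|\leq R$ which moves at most two particles. For a function $f$ of $Z$, set
\[
[f]_s(Z)=\sup_{\xi\text{ displacement}}\jp{\xi}^{-s}|f(Z+\xi)| .
\]
Define
\begin{equation}\label{eq:Rdef}
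\Rc_s\Phi=\sum_j[\nabla^2_{z_j}\Phi]_s+\sum_{j\neq k}\jp{x_{jk}}^{-8}\Big([\nabla_{z_j}\nabla_{p_j}\Phi]_s+[\nabla_{z_k}\nabla_{p_j}\Phi]_s\Big).
\end{equation}

\begin{prop}\label{prop:ito}
Let $\psi\in L^2(\R^{dN})$ be normalized, and let $\E_t$ be the expectation associated with $e^{-itH_N}\psi$. Let $\Phi\in C^2(\R^{2dN})$ be real, with $\Phi,\nabla\Phi,\nabla^2\Phi,\Lc\Phi$ bounded. For every $s\geq0$,
\[
\E_t\Phi\leq\E_0\Phi+\int_0^t\E_\tau\big[\Lc\Phi+C_s\Rc_s\Phi\big]d\tau+C_stN^2R^{-s}\|\nabla^2\Phi\|_{L^\infty},
\]
where $C_s$ depends only on $s$, $V$, and the window.
\end{prop}
\begin{proof}
By density, we may take $\psi\in\Sc$. This class is preserved by $e^{-itH_N}$. Since $\frac{d}{dt}\E_t\Phi$ is the expectation of $i[H_N,\Op(\Phi)]$, we compare the terms of this commutator with those of $\Op(\Lc\Phi)$.

We start with two particles. For $\phi$ on $\R^{4d}$, let
\[
B(\phi)=i[V(y_1-y_2),\Op(\phi)]+\Op\big(\nabla W(x_{12})\cdot(\nabla_{p_1}-\nabla_{p_2})\phi\big).
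\]
If $\phi$ depends only on positions, then $\Op(\phi)$ is a multiplication operator and $B(\phi)=0$. Moreover, $\Op(p_j)=D_j$ and $\Op(\nabla W(x_{12}))=\nabla V(y_1-y_2)$, so $B(p_j)=0$. Thus, for any fixed $z=(x,p)\in\R^{4d}$, we have $B(\phi)=B(\phi_z)$, where
\[
\phi_z(x',p')=\phi(x',p')-\phi(x',p)-\nabla_p\phi(z)\cdot(p'-p).
\]
Let $\mu(z)=\sup_{\xi\in\R^{4d}}\jp{\xi}^{-s}|\nabla\nabla_p\phi(z+\xi)|$. Taylor's formula gives
\[
|\phi_z(z')|+|\nabla_p\phi_z(z')|\lesssim\jp{z-z'}^{s+2}\mu(z).
\]
Since $g$ and $V$ are Schwartz, for every $k$,
\[
|\langle g_z,g_{z'}\rangle|\lesssim\jp{z-z'}^{-k},\qquad|\langle g_z,V(y_1-y_2)g_{z'}\rangle|\lesssim\jp{z-z'}^{-k}\jp{x_{12}}^{-k}.
\]
Inserting the integral which defines $\Op$, we obtain, for every $k$,
\[
|\langle g_z,B(\phi)g_{z'}\rangle|=|\langle g_z,B(\phi_z)g_{z'}\rangle|\lesssim\jp{z-z'}^{-k}\jp{x_{12}}^{-8}\mu(z).
\]
The function $\jp{x_{12}}^{-8}\mu(z)$ changes by at most a factor $C\jp{z-z'}^{s+8}$ between $z$ and $z'$. Writing $f=\Tc^*\Tc f$ and using $2|\Tc f(z)\Tc f(z')|\leq|\Tc f(z)|^2+|\Tc f(z')|^2$, we conclude that
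\begin{equation}\label{eq:B2}
|\langle f,B(\phi)f\rangle|\lesssim\int\jp{x_{12}}^{-8}\mu(z)|\Tc f(z)|^2dz .
\end{equation}

For one particle, let $B'(\phi)=\frac i2[D^2,\Op(\phi)]-\Op(p\cdot\nabla_x\phi)$. This vanishes for affine $\phi$. By translation covariance, for every $p_0\in\R^d$,
\[
B'(\phi)=\tfrac i2[(D-p_0)^2,\Op(\phi)]-\Op((p-p_0)\cdot\nabla_x\phi).
\]
To estimate $\langle g_z,B'(\phi)g_{z'}\rangle$, take $p_0$ to be the momentum of $z$ and subtract from $\phi$ its affine Taylor polynomial at $z$. The preceding argument then gives
\begin{equation}\label{eq:B1}
|\langle f,B'(\phi)f\rangle|\lesssim\int\sup_{\xi\in\R^{2d}}\jp{\xi}^{-s}|\nabla^2\phi(z+\xi)|\,|\Tc f(z)|^2dz .
\end{equation}

For $N$ particles and a given pair $j,k$, apply $\Tc$ to the wave function in all other variables and freeze those variables. Use \eqref{eq:B2} in the two remaining ones, and integrate over the frozen variables. Treat each kinetic term in the same way with \eqref{eq:B1}. The shifts with $|\xi|\leq R$ produce $\Rc_s\Phi$. Those with $|\xi|>R$ produce the last term in the statement.
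\end{proof}

\section{The a priori estimate}\label{sec:AP}
Fix $\delta=10^{-3}$. The goal of this section is the following estimate, which uses no symmetry of the wave function.

\begin{prop}\label{prop:AP}
Let $T,\kappa,q>0$. For all $R\geq1$, $N\leq R^\kappa$, and normalized $\psi\in L^2(\R^{dN})$,
\[
\sup_{0\leq t\leq T}\Pb_t(X>R^3)\lesssim\Pb_0(X>R^{\delta/4})+R^{-q}.
\]
\end{prop}

We may assume that $R$ is large. We use the parameters
\begin{equation}\label{eq:par}
E=R^{3+2\delta},\quad \nu=E^{1/2}=R^{1.501},\quad u=R^{0.99},\quad\lambda=R^{0.6},\quad Y=\frac{\nu E}{u^2}=R^{2.523},
\end{equation}
and the weight $w(x)=\jp{x/R}^{-4}$. A configuration is \emph{controlled} if
\begin{equation}\label{eq:ctrl}
\max_j|p_j|\leq C_0R,\qquad\sup_{a\in\R^d}\sum_jw(x_j-a)e_j\leq C_0E .
\end{equation}
This implies $N_Q\lesssim\nu$ for all $Q$, and hence $n_j\lesssim\nu$ for all $j$. A displacement preserves \eqref{eq:ctrl} with a larger $C_0$. Only finitely many values of $C_0$ occur below, all depending only on $V$ and the window, and we suppress them.

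We abbreviate $[f]=[f]_{20}$ and $\Rc=\Rc_{20}$. The chain rule will also produce the quadratic expression
\begin{equation}\label{eq:Qdef}
\Qc f=\sum_j\Big((1+R^{-1/2}n_j)[\nabla_{z_j}f]^2+R^{1/2}n_j[\nabla_{p_j}f]^2\Big).
\end{equation}
A displacement $\xi$ changes each of $\jp{x_{jk}}$, $\jp{(x_j-a)/R}$, and $\jp{p_j}$ by a factor at most $C\jp{\xi}$. As a result, each of the majorants for derivatives given below changes by a factor at most $C\jp{\xi}^{20}$. A pointwise bound for a derivative $f$ on controlled configurations therefore gives the same bound for $[f]$.

\subsection{Local energies}
The function $\nabla W$ is odd, and
$\Lc\varepsilon_j=-\sum_k\nabla W(x_{jk})\cdot(p_j+p_k)$. Hence, for any numbers $\theta_j$,
\begin{equation}\label{eq:flux}
\sum_j\theta_j\Lc\varepsilon_j=-\sum_{j,k}(\theta_j-\theta_k)\nabla W(x_{jk})\cdot p_j .
\end{equation}
For $a\in R\Z^d$, define
\[
\Ec_a=\sum_jw(x_j-a)\varepsilon_j .
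\]
By Lemma \ref{lem:wss}, every configuration satisfies
\begin{equation}\label{eq:Epos}
\Ec_a\sim\sum_jw(x_j-a)e_j .
\end{equation}

\begin{lemma}\label{lem:En}
On controlled configurations, $|\Lc\Ec_a|+\Rc\Ec_a\lesssim\Ec_a$ and $\Qc\Ec_a\lesssim R^3\Ec_a$.
\end{lemma}
\begin{proof}
Write $w_j=w(x_j-a)$. We have $|\Lc w_j|\lesssim w_j$ and $|w_j-w_k|\lesssim R^{-1}w_j\jp{x_{jk}}^5$. The bound on $\Lc\Ec_a$ follows from \eqref{eq:flux} and $|p_j|\lesssim R$. Next,
\[
|\nabla_{z_j}\Ec_a|+|\nabla_{z_j}^2\Ec_a|\lesssim w_j(|p_j|+n_j),\qquad|\nabla_{p_j}\Ec_a|\lesssim w_j\jp{p_j},\qquad|\nabla_{z_k}\nabla_{p_j}\Ec_a|\lesssim w_j
\]
for all $j,k$. These give $\Rc\Ec_a\lesssim\sum_jw_je_j$. Since $|p_j|+n_j\lesssim\nu$, they also give
\[
\Qc\Ec_a\lesssim(R^{-1/2}\nu^2+R^{1/2}\nu)\sum_jw_je_j\lesssim R^3\Ec_a .\qedhere
\]
\end{proof}

\subsection{The energy ahead of a particle}
Let $\ell$ be a large constant, and define
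\[
\Psi_l(x)=\ell\arctan(x^l/\ell)\,w(x),\qquad v_l(x)=\jp{x^l/\ell}^{-2}w(x).
\]
We fix $\ell$ so that Lemma \ref{lem:wss} applies to all translates of $v_l$ for large $R$. The derivatives of $\Psi_l$ of order at most two are $O(w)$. If $\mathbf e_l$ is the $l$-th unit vector, then
\begin{equation}\label{eq:Psi}
\nabla\Psi_l=v_l\mathbf e_l+O(w/R),\qquad\jp{x}^{-6}\leq v_l(x)\leq w(x).
\end{equation}
For $\tau\in\R$, set
\[
c(\tau)=\frac{\tau}{\tau^2+u^2},\qquad b(\tau)=\frac{|\tau|}{(\tau^2+u^2)^{1/2}} .
\]
Then $\tau c(\tau)=b(\tau)^2$, $|c|\leq b/u$, and $|c^{(k)}|\lesssim u^{-k-1}$. The function $b$ is $u^{-1}$-Lipschitz.

Fix a particle $i$. In this subsection and the next, $w_j$, $v_{l,j}$, $\Psi_{l,j}$ denote the values of $w$, $v_l$, $\Psi_l$ at $x_j-x_i$. Define
\begin{align}
G_i&=\sum_{l}\sum_j\Psi_{l,j}\Big(c(p_i^l-p_j^l)|p_j|^2+c(p_i^l)U_j\Big),\label{eq:G}\\
\Dc_i&=\sum_{l}\sum_jv_{l,j}\Big(b(p_i^l-p_j^l)^2|p_j|^2+b(p_i^l)^2n_j\Big).\label{eq:D}
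\end{align}
Roughly speaking, $G_i$ is the energy ahead of particle $i$ minus the energy behind it, divided by the relative velocity. It decreases at the rate $\Dc_i$ as the particle moves through the gas.

\begin{lemma}\label{lem:G}
There is $c_0>0$ such that, on controlled configurations,
\[
\Lc G_i\leq-c_0\Dc_i+C\big((\Dc_iY)^{1/2}+Y\big),\qquad\Rc G_i\lesssim(\Dc_iY)^{1/2}+Y .
\]
\end{lemma}
\begin{proof}
Put $\Jc=u^{-1}\sum_lb(p_i^l)\sum_jv_{l,j}n_j|p_j|$. By \eqref{eq:ctrl} and Cauchy--Schwarz,
\begin{equation}\label{eq:J}
u^{-2}\sum_jw_jn_j|p_j|^2\lesssim Y,\qquad u^{-1}\sum_jw_je_j\lesssim Y,\qquad\Jc\lesssim(\Dc_iY)^{1/2}.
\end{equation}
We divide $\Lc G_i$ into three parts.

First let $\Lc$ fall on $\Psi_{l,j}$. By \eqref{eq:Psi}, $\Lc\Psi_{l,j}=-v_{l,j}(p_i^l-p_j^l)+O(w_j)$. This part equals
\[
-\sum_{l,j}v_{l,j}\Big(b(p_i^l-p_j^l)^2|p_j|^2+b(p_i^l)^2U_j\Big)+\sum_{l,j}v_{l,j}c(p_i^l)p_j^lU_j+O(E/u).
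\]
The first term is at most $-c_0\Dc_i$ by Lemma \ref{lem:wss}. The second is $O(\Jc)$.

Next let $\Lc$ fall on the arguments of $c$. Every force is $O(\nu)$ and $|c'|\lesssim u^{-2}$, so this part is $O(Y)$.

The remaining part is
\[
\sum_lc(p_i^l)\sum_j\Psi_{l,j}\Lc\varepsilon_j+\sum_{l,j}\Psi_{l,j}\big(c(p_i^l-p_j^l)-c(p_i^l)\big)\Lc|p_j|^2 .
\]
By \eqref{eq:Psi}, $|\Psi_{l,j}-\Psi_{l,k}|\lesssim(v_{l,j}+w_j/R)\jp{x_{jk}}^7$. Thus \eqref{eq:flux} bounds the first sum by $C(\Jc+E/u)$. In the second sum, the difference of the two values of $c$ is $O(|p_j|/u^2)$, and $\Lc|p_j|^2=O(n_j|p_j|)$. That sum is $O(Y)$ by \eqref{eq:J}. This proves the first assertion.

We turn to derivatives. The term $j=i$ in \eqref{eq:G} vanishes identically. For $j\neq i$ and any $k$, we claim that
\begin{gather}
|\nabla_{z_j}G_i|+|\nabla^2_{z_j}G_i|\lesssim\frac{w_je_j}{u},\qquad|\nabla_{p_j}G_i|\lesssim\frac{w_jR^2}{u^2},\label{eq:dG1}\\
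|\nabla_{z_k}\nabla_{p_j}G_i|\lesssim\frac1u\sum_lb(p_i^l)v_{l,j}|p_j|+w_j\Big(\frac1u+\frac{|p_j|^2}{u^2}\Big).\label{eq:dG2}
\end{gather}
The bounds \eqref{eq:dG1} follow by direct differentiation, using $\sum_kw_k|\partial^\alpha W(x_{jk})|\lesssim w_jn_j$. For \eqref{eq:dG2}, start from
\[
\nabla_{p_j}G_i=\sum_l\Psi_{l,j}\Big(2c(p_i^l-p_j^l)p_j-c'(p_i^l-p_j^l)|p_j|^2\mathbf e_l\Big).
\]
A position derivative is estimated by \eqref{eq:Psi} together with $|c(p_i^l-p_j^l)|\leq b(p_i^l)/u+C|p_j|/u^2$. A momentum derivative is $O(w_j(u^{-1}+|p_j|u^{-2}+|p_j|^2u^{-3}))$. Both are within \eqref{eq:dG2}. Under a displacement, $b(p_i^l)$ and $|p_j|$ increase by at most $|\xi|/u$ and $|\xi|$. The resulting terms are covered by the second summand in \eqref{eq:dG2}, so this majorant also has the stability required above.

For the particle $i$ itself and any $k$,
\begin{equation}\label{eq:dG3}
|\nabla_{z_i}G_i|+|\nabla^2_{z_i}G_i|\lesssim E/u,\qquad|\nabla_{p_i}G_i|+|\nabla_{z_k}\nabla_{p_i}G_i|\lesssim E/u^2 .
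\end{equation}
Substituting \eqref{eq:dG1}--\eqref{eq:dG3} in \eqref{eq:Rdef} gives $\Rc G_i\lesssim\Jc+Y$. We conclude by \eqref{eq:J}.
\end{proof}

\subsection{The energy of a fast particle}
Define the corrected energy of particle $i$ and a positive majorant for it by
\[
K_i=|p_i|^2+2U_i+\lambda^{-1}G_i,\qquad K_i^\sharp=|p_i|^2+R^{2-2\delta}.
\]
The second condition in \eqref{eq:ctrl} alone gives $|G_i|\lesssim E/u\leq\lambda\nu$, and therefore
\begin{equation}\label{eq:Kp}
\big|K_i-|p_i|^2\big|\lesssim\nu .
\end{equation}
We call $i$ \emph{fast} if $|p_i|\geq R^{1-\delta}$. For a fast particle in a controlled configuration, $K_i\sim K_i^\sharp\sim|p_i|^2$. The work done on $i$ by the particles travelling with it is
\[
I_i=-2\sum_{j:\,|p_j-p_i|\leq u}\nabla W(x_{ij})\cdot p_j .
\]

\begin{lemma}\label{lem:K}
Let $A\geq1$. On controlled configurations, every fast particle satisfies
\[
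\Lc K_i+A\Big(\Rc K_i+\frac{\Qc K_i}{K_i^\sharp}\Big)\leq I_i+C_AR^{2-2\delta}.
\]
Every particle satisfies the crude bound $|\Lc K_i|+|I_i|+\Rc K_i+\Qc K_i\lesssim R^5$.
\end{lemma}
\begin{proof}
We first estimate the error terms, for arbitrary $i$. Since $\Rc(|p_i|^2+2U_i)\lesssim n_i$, Lemma \ref{lem:G} gives
\[
\Rc K_i\lesssim\nu+\lambda^{-1}\big((\Dc_iY)^{1/2}+Y\big).
\]
For $j\neq i$, \eqref{eq:dG1} gives
\[
|\nabla_{z_j}K_i|\lesssim\jp{x_{ij}}^{-8}+\frac{w_je_j}{u\lambda},\qquad|\nabla_{p_j}K_i|\lesssim R^{-1/2}w_j .
\]
The first majorant is $O(R^{1/2})$, and its sum over $j$ is $O(\nu)$. The terms $j\neq i$ therefore contribute $O(E)$ to \eqref{eq:Qdef}. By \eqref{eq:dG3}, $|\nabla_{z_i}K_i|\lesssim\nu$ and $|\nabla_{p_i}K_i|\lesssim R$. Hence
\begin{equation}\label{eq:QK}
\Qc K_i\lesssim E(1+R^{-1/2}n_i).
\end{equation}
For the drift, we use the identity
\begin{equation}\label{eq:work}
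\Lc(|p_i|^2+2U_i)=-2\sum_j\nabla W(x_{ij})\cdot p_j .
\end{equation}
We have $\Dc_i\lesssim E$, and the proof of Lemma \ref{lem:G} shows $|\Lc G_i|\lesssim E$. The crude bound follows.

Now let $i$ be fast. Then $|p_i|>u$, and \eqref{eq:Psi} implies
\[
\Dc_i\gtrsim\sum_j\jp{x_{ij}}^{-6}\big(n_j+|p_j|^2\mathbf 1_{|p_j-p_i|>u}\big).
\]
By Cauchy--Schwarz over unit cubes,
\[
n_i^2\lesssim\sum_Q\jp{\operatorname{dist}(x_i,Q)}^{-8}N_Q^2\lesssim\sum_j\jp{x_{ij}}^{-8}n_j\lesssim\Dc_i .
\]
Consequently, the terms of \eqref{eq:work} with $|p_j-p_i|>u$ sum to $O(n_i^{1/2}\Dc_i^{1/2})=O(\Dc_i^{3/4})$. Collecting these estimates, the left-hand side in the lemma is at most
\[
I_i-\frac{c_0\Dc_i}{\lambda}+C_A\Big(\Dc_i^{3/4}+\frac{(\Dc_iY)^{1/2}+Y}{\lambda}+\nu+R^{1/2+4\delta}\Dc_i^{1/2}\Big).
\]
By Young's inequality, this is at most
\[
I_i+C_A\big(\lambda^3+Y/\lambda+\nu+\lambda R^{1+8\delta}\big).
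\]
The four exponents of $R$ are $1.8$, $1.923$, $1.501$, and $1.608$. All are smaller than $2-2\delta$.
\end{proof}

The terms $I_i$ are too large individually, but they cancel to leading order in a sum over $i$.

\begin{lemma}\label{lem:I}
Let $r\geq2$ be an integer. On controlled configurations,
\[
\Big|\sum_iK_i^{r-1}I_i\Big|\lesssim\sum_{i\text{ fast}}K_i^r+NR^5R^{(2-2\delta)(r-1)} .
\]
\end{lemma}
\begin{proof}
Since $\nabla W$ is odd,
\[
\sum_iK_i^{r-1}I_i=-\sum_{i,j:\,|p_i-p_j|\leq u}\nabla W(x_{ij})\cdot\big(K_i^{r-1}p_j-K_j^{r-1}p_i\big).
\]
For each pair in this sum, $K_i^\sharp\sim K_j^\sharp$, and \eqref{eq:Kp} gives $|K_i-K_j|\lesssim u(K_i^\sharp)^{1/2}$. The vector in parentheses is therefore $O(u(K_i^\sharp)^{r-1})$.

If $i$ is fast, each partner $j$ has $|p_j|^2\gtrsim K_i^\sharp$. By \eqref{eq:ctrl}, the sum of $|\nabla W(x_{ij})|$ over these partners is $O(E/K_i^\sharp)$. Since
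\[
uE=R^{3.992}\leq R^{4-4\delta}\leq(K_i^\sharp)^2,
\]
the contribution of $i$ is $O(K_i^r)$. If $i$ is not fast, use $K_i^\sharp\leq2R^{2-2\delta}$ and $un_i\lesssim R^5$.
\end{proof}

\subsection{The Lyapunov function}
\begin{proof}[Proof of Proposition \ref{prop:AP}]
Let $r$ be a large even integer. Let $\alpha$ run over the centers $a\in R\Z^d$ and the particles $i$. Put
\[
y_a=y_a^\sharp=\frac{\Ec_a}{R^{3+\delta}},\qquad y_i=\frac{K_i}{R^{2-\delta}},\qquad y_i^\sharp=\frac{K_i^\sharp}{R^{2-\delta}},\qquad\Fc=\sum_\alpha y_\alpha^r .
\]
The sum defines a smooth function, since $\sum_aw(x-a)\lesssim1$. Fix a smooth $\vartheta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
\Phi=\chi(\Fc),\qquad\chi(\tau)=\int_0^\tau\frac{\vartheta(R^{-\delta r}\tau')}{(1+\tau')^2}d\tau' .
\]
Then $0\leq\Phi\leq1$, and $\Phi=\Fc/(1+\Fc)$ where $\Fc\leq R^{\delta r}$. We call a quantity \emph{negligible} if it is $O(R^{C_\kappa-\delta r/2})$ with $C_\kappa$ independent of $r$.

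\smallskip
\emph{Step 1: the support of $\nabla\Phi$.} Suppose $\Fc\leq2R^{\delta r}$. Then $\Ec_a\leq2E$ for all $a$ and $|K_i|\leq2R^2$ for all $i$. By \eqref{eq:Epos} and \eqref{eq:Kp}, the configuration is controlled, with $C_0$ independent of $r$. Thus Proposition \ref{prop:ito} applies to $\Phi$, and $\|\nabla^2\Phi\|_{L^\infty}$ is bounded by a power of $R$. Choose $s\geq100r$ so large that the last term in that proposition is negligible. Both $\Lc\Phi$ and $\Rc_s\Phi$ vanish unless $Z$ is controlled, which we assume in Steps 2 and 3.

\smallskip
\emph{Step 2: the chain rule.} On controlled configurations, $|y_\alpha|\lesssim y_\alpha^\sharp$ and $\sum_\alpha y_\alpha^\sharp\lesssim NR^\delta$. If $\delta r\geq\kappa$, then also
\[
1+\Fc\sim1+\sum_\alpha(y_\alpha^\sharp)^r .
\]
A displacement $\xi$ changes each $y_\alpha^\sharp$ by a factor at most $C\jp{\xi}^{20}$ in either direction. It therefore changes $1+\Fc$ by a factor at most $C\jp{\xi}^{20r}$.

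We have $|\chi^{(k)}(\tau)|\lesssim(1+\tau)^{-k-1}$ for $k=1,2$. For any first-order derivative $\partial$, Cauchy--Schwarz gives
\[
|\partial\Fc|^2\leq r^2\Fc\sum_\alpha y_\alpha^{r-2}|\partial y_\alpha|^2 .
\]
In the second sum of \eqref{eq:Rdef}, we separate products of first derivatives by
\[
|\nabla_{z_k}f||\nabla_{p_j}f|\leq R^{-1/2}|\nabla_{z_k}f|^2+R^{1/2}|\nabla_{p_j}f|^2,
\]
with $f=\Fc$ or $f=y_\alpha$. Since $s\geq100r$, the weight $\jp{\xi}^{-s}$ absorbs all factors arising from the displacement. We obtain
\begin{equation}\label{eq:chain}
\Rc_s\Phi\lesssim(1+\Fc)^{-2}\sum_\alpha\Big((y_\alpha^\sharp)^{r-1}\Rc y_\alpha+(y_\alpha^\sharp)^{r-2}\Qc y_\alpha\Big).
\end{equation}

\smallskip
\emph{Step 3: the differential inequality.} We claim that
\begin{equation}\label{eq:Lyap}
\Lc\Phi+C_s\Rc_s\Phi\leq C\Phi+\text{negligible}.
\end{equation}
Suppose first that $\Fc>R^{\delta r}$. By Lemma \ref{lem:En}, the crude bound of Lemma \ref{lem:K}, and \eqref{eq:chain}, the left-hand side is $O(R^{C_\kappa}(1+\Fc)^{-1})$. This is negligible.

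Suppose now that $\Fc\leq R^{\delta r}$. Then $\chi'(\Fc)=(1+\Fc)^{-2}$, and the left-hand side of \eqref{eq:Lyap} is at most
\[
(1+\Fc)^{-2}\sum_\alpha\Big(ry_\alpha^{r-1}\Lc y_\alpha+C(y_\alpha^\sharp)^{r-1}\Rc y_\alpha+C(y_\alpha^\sharp)^{r-2}\Qc y_\alpha\Big).
\]
By Lemma \ref{lem:En}, the summand for a center $a$ is at most
\[
C(y_a^r+R^{-\delta}y_a^{r-1})\lesssim y_a^r+R^{-\delta(r-1)}y_a .
\]
The particles which are not fast have $y_i^\sharp\leq2R^{-\delta}$, so their total contribution is negligible. A fast particle has $y_i\sim y_i^\sharp\geq R^{-\delta}$. Lemma \ref{lem:K}, with $A$ large in terms of $r$ and $s$, bounds its summand by
\[
rR^{\delta-2}y_i^{r-1}I_i+Cy_i^r .
\]
The sum of the terms containing $I_i$ may be extended to all particles at negligible cost. By Lemma \ref{lem:I}, it is then $O(\Fc)$ plus a negligible quantity. Since $\Fc(1+\Fc)^{-2}\leq\Phi$, this proves \eqref{eq:Lyap}.

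\smallskip
\emph{Step 4: conclusion.} Proposition \ref{prop:ito} and Gr\"onwall's inequality give
\[
\E_t\Phi\lesssim\E_0\Phi+R^{C_\kappa-\delta r/2},\qquad0\leq t\leq T .
\]
If $X\leq R^{\delta/4}$, then $\Ec_a\lesssim R^{d+\delta/2}\leq R^{3+\delta/2}$. This is where the restriction $d\leq3$ is essential. Such a configuration is controlled and has $|y_\alpha|\lesssim R^{-\delta/2}$ for all $\alpha$, so $\Phi$ is negligible there.

In the other direction, a controlled configuration has $X\lesssim\nu R$. Hence $X>R^3$ forces $\Fc>2R^{\delta r}$ and $\Phi\geq1/2$. Choosing $r$ large in terms of $\kappa$ and $q$ completes the proof.
\end{proof}

Let $\om_t^L$ denote the Schr\"odinger evolution of the finite state $\om^L$ from Remark \ref{rem:loc}.

\begin{cor}\label{cor:AP}
Let $\Bc$ be a bounded set of states. For every $k$,
\[
\sup_{0\leq t\leq T}|\om_t^L|_k\lesssim L,\qquad\forall\,\om\in\Bc,\ L\geq1 .
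\]
\end{cor}
The point is that the power of $L$ does not depend on $k$.
\begin{proof}
The commutator of $D_j^\alpha$ with $H_N$ is a differential operator in $y_j$ of order less than $|\alpha|$, with coefficients $O(N)$. By induction on $k$,
\begin{equation}\label{eq:crude}
\|\jp{D_j}^ke^{-itH_N}\psi\|\lesssim N^k\|\jp{D_j}^k\psi\| .
\end{equation}
In the state $\om^L$ we have $\E N^k\lesssim L^{dk}$. Since $X\leq\sum_j\jp{p_j}$, the bound \eqref{eq:crude} gives $\E_tX^{2k}\lesssim L^{C_k}$ for some $C_k$.

Fix $k$ and take $R=L^{1/(3k)}$. By Lemma \ref{lem:mom} and Markov's inequality, $\Pb_0(X>R^{\delta/4})+\Pb(N>L^4)\lesssim L^{-q}$ for every $q$. Apply Proposition \ref{prop:AP}, with $\kappa=12k$, to each eigenvector of $\om^L$ with $N\leq L^4$, and average. This gives $\Pb_t(X>R^3)\lesssim L^{-q}$ for every $q$. Therefore
\[
\E_tX^k\leq R^{3k}+(\E_tX^{2k})^{1/2}\,\Pb_t(X>R^3)^{1/2}\lesssim L .
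\]
Since $k$ is arbitrary, Lemma \ref{lem:mom} completes the proof.
\end{proof}

\section{Well-posedness for the local hierarchy}\label{sec:WP}

\subsection{Truncation}
Let $M\geq2$. Fix a real even $\varphi\in C_c^\infty(\R^d)$ equal to $1$ near the origin. The operator $\frac12D^2\varphi(D/M)$ is convolution with $M^{d+2}\phi(Mx)$ for some $\phi\in\Sc$. Let $\tau_M(D)$ be convolution with the restriction of this kernel to $|x|\leq1$. The discarded part has $L^1$ norm $O(M^{-k})$ for every $k$. Hence
\begin{equation}\label{eq:tau}
|\tau_M(p)|\lesssim M^2,\qquad\big|\tau_M(p)-\tfrac12|p|^2\big|\lesssim M^{-k}\jp{p}^{k+2}.
\end{equation}

Partition $\R^d$ into cubes of side $M$, which we call cells. A \emph{bond} $\beta$ is a single cell or the union of two touching cells. For a single cell, let $\tilde h_\beta$ be the part of $\dG(\tau_M(D))$ and of the pair interaction internal to that cell. For two cells, let $\tilde h_\beta$ be the hopping and the interaction between them. Each $\tilde h_\beta$ commutes with $N_\beta$, and $|\tilde h_\beta|\lesssim M^2N_\beta+N_\beta^2$. Set
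\begin{equation}\label{eq:hb}
h_\beta=\tilde h_\beta\mathbf 1_{N_\beta\leq M^4}\in\Af(\beta),\qquad\|h_\beta\|\lesssim M^8 .
\end{equation}

\begin{lemma}\label{lem:trunc}
For every $q$ there is $k$ such that, for all regular $\om$, $L\geq1$, and $A\in\Af(\La_L)$,
\[
\Big|\om([H,A])-\sum_\beta\om([h_\beta,A])\Big|\lesssim L^dM^{-q}(1+|\om|_k)\|A\| .
\]
Here \eqref{eq:comm} is taken with $\La=\La_L$ and $\zeta=\zeta_L$. Only bonds meeting $\La_L$ contribute to the sum.
\end{lemma}
\begin{proof}
We make three replacements, and we bound each error by $|\om([B,A])|\leq2\|B\|_\om\|A\|$ for a symmetric operator $B$.

First, let $\mathsf b=\zeta_L(\tau_M(D)-\frac12D^2)\zeta_L$. By \eqref{eq:tau},
\[
\|\dG(\mathsf b)\|_\om^2=\Tr(\mathsf b^2\gamma^{(1)})+\Tr\big((\mathsf b\otimes\mathsf b)\gamma^{(2)}\big)\lesssim M^{-2k}L^{2d}|\om|_{2k+4}.
\]
The kernel of $\tau_M(D)-\zeta_L\tau_M(D)\zeta_L$ vanishes when either variable lies in $\La_L$. Its second quantization therefore commutes with $A$.

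Second, we discard the interactions between cells which do not touch. Since $V$ decays rapidly and $\|N_QN_{Q'}\|_\om^2\lesssim|\om|_4$, the error is $O(L^dM^{-q}(1+|\om|_4)\|A\|)$. Interactions between two particles outside $\La_L$ commute with $A$. We are left with $\sum_\beta\om([\tilde h_\beta,A])$.

Third, $\om(N_\beta^k)\lesssim M^{dk}(1+|\om|_k)$ and $d<4$. Hence
\[
\|\tilde h_\beta-h_\beta\|_\om^2\lesssim M^{-4k}\om(N_\beta^{k+4})\lesssim M^{12-k}(1+|\om|_{k+4}).
\]
At most $O(L^d)$ bonds contribute.
\end{proof}

\begin{remark}\label{rem:indep}
The same proof shows that, for any admissible $\La$ and $\zeta$, the expression \eqref{eq:comm} equals $\lim_{M\to\infty}\sum_\beta\om([h_\beta,A])$. It is thus independent of these choices. For $\om_t^L$, the bound \eqref{eq:crude} lets us omit $\zeta$ and use the full interaction. So \eqref{eq:comm} is then the actual commutator with $H$, and $\om_t^L$ is a regular solution.
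\end{remark}

\subsection{Iterated Duhamel expansion}
The next proposition expresses any regular solution locally in terms of its initial datum.

\begin{prop}\label{prop:Duh}
Fix $T>0$. There are linear maps $\alpha_t^L:\Af(\La_L)\to\Af(\La_{2L})$ of norm one, for $L\geq1$ and $0\leq t\leq T$, with the following property. For every $q$ there is $k$ such that every regular solution satisfies
\[
|\om_t(A)-\om_0(\alpha_t^LA)|\lesssim L^{-q}\Big(1+\sup_{0\leq\tau\leq T}|\om_\tau|_k\Big)\|A\|,\qquad\forall A\in\Af(\La_L).
\]
\end{prop}
\begin{proof}
We may assume that $L$ is large, taking the identity map otherwise. Let $M=L^{1/10}$, and let $\La\supset\La_L$ be the union of the cells contained in $\La_{2L}$. Define
\[
H^c=\sum_{\beta\subset\La}h_\beta,\qquad\alpha_tA=\alpha_t^LA=e^{itH^c}Ae^{-itH^c}\in\Af(\La).
\]
By \eqref{eq:hier}, $\tau\mapsto\om_\tau$ is Lipschitz for $\|\cdot\|_\La$. We may therefore differentiate:
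\[
\frac{d}{d\tau}\om_\tau(\alpha_{t-\tau}A)=i\om_\tau([H,\alpha_{t-\tau}A])-i\om_\tau([H^c,\alpha_{t-\tau}A]).
\]
Apply Lemma \ref{lem:trunc} with $2L$ in place of $L$. Up to an error of the required size, the right-hand side is the sum of $i\om_\tau([h_\beta,\alpha_{t-\tau}A])$ over the \emph{boundary bonds}, which have one cell in $\La$ and one outside.

For every bond, let
\[
c_\beta(t)=\sup\big\{\|[\alpha_tA,B]\|:B\in\Af(\beta),\ \|B\|\leq1\big\}\leq2\|A\| .
\]
Write $\beta'\sim\beta$ if $\beta'\subset\La$ shares a cell with $\beta$, and let $H_\beta=\sum_{\beta'\sim\beta}h_{\beta'}$. For $B\in\Af(\beta)$, the Jacobi identity shows that $F(t)=[A,\alpha_{-t}B]$ solves
\[
F'=-i[\alpha_{-t}H_\beta,F]-i\big[[A,\alpha_{-t}H_\beta],\alpha_{-t}B\big].
\]
The first term generates a norm-preserving evolution. Duhamel's formula and \eqref{eq:hb} yield the inequalities of Lieb and Robinson,
\[
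c_\beta(t)\leq c_\beta(0)+CM^8\sum_{\beta'\sim\beta}\int_0^tc_{\beta'}(\tau)d\tau .
\]
The sum has a bounded number of terms, and $c_\beta(0)=0$ unless $\beta$ meets $\La_L$. Starting from a boundary bond, we can therefore iterate $m\sim L/M=M^9$ times without meeting a nonzero initial term. This gives
\[
c_\beta(t)\leq2\|A\|\frac{(CM^8T)^m}{m!}\leq2\|A\|\Big(\frac{C'T}{M}\Big)^m .
\]
There are $O(L^d)$ boundary bonds, each with $\|h_\beta\|\lesssim M^8$. Their total contribution is $O(L^{-q}\|A\|)$ for every $q$.
\end{proof}

\subsection{Uniqueness}
Let $\om_t$ and $\om_t'$ be regular solutions. Proposition \ref{prop:Duh} implies
\begin{equation}\label{eq:two}
\|\om_t-\om_t'\|_{\La_L}\leq\|\om_0-\om_0'\|_{\La_{2L}}+CL^{-q}\Big(1+\sup_{0\leq\tau\leq T}\big(|\om_\tau|_k+|\om'_\tau|_k\big)\Big),
\end{equation}
with $k=k(q)$. If $\om_0=\om_0'$, letting $L\to\infty$ gives $\om_t=\om_t'$.

\subsection{Existence}
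Let $\Bc$ be a bounded set of states and $\om\in\Bc$. For $L\leq L'\leq2L$, the states $\om^L$ and $\om^{L'}$ agree on $\La_{2L}$. By \eqref{eq:two} and Corollary \ref{cor:AP}, $\|\om_t^{L'}-\om_t^L\|_{\La_L}\lesssim L^{1-q}$ for every $q$. Summing over dyadic scales, we find that for every $q$,
\begin{equation}\label{eq:Cauchy}
\sup_{0\leq t\leq T}\|\om_t^{L'}-\om_t^L\|_{\La_L}\lesssim L^{-q},\qquad\forall L'\geq L\geq1 .
\end{equation}
Hence $\om_t^L$ converges in every local norm to a state $S_t\om$, uniformly for $t\in[0,T]$, and $S_0\om=\om$. To see that the limit is regular, we remove the factor $L$ from Corollary \ref{cor:AP}.

\begin{lemma}\label{lem:unif}
For every $k$, we have $|\om_t^L|_k\lesssim1$, uniformly in $\om\in\Bc$, $L\geq1$, and $0\leq t\leq T$.
\end{lemma}
\begin{proof}
Let $\rho$ be any lattice translate of any $\om^L$. These states form a bounded set. Each has compact support, so $\rho^{L'}=\rho$ for large $L'$. By \eqref{eq:Cauchy}, the Schr\"odinger evolution $\rho_t$ satisfies
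\[
\|\rho_t-\rho_t^{P}\|_{\La_P}\lesssim P^{-q},\qquad\forall P\geq2 .
\]

Now use a window supported in the unit ball, and let $Q=[0,1)^d$. By inclusion--exclusion, a symmetric function of the points with $x_j\in Q$ is a sum of $m$-body functions supported in $(Q\times\R^d)^m$. The quantizations of these act on $L^2(\La_2)^{\otimes m}$. Thus $\Op(\mathbf 1_{X_Q>P})$ is an element of $\Af(\La_2)$ of norm at most one. By Markov's inequality, Lemma \ref{lem:mom}, and Corollary \ref{cor:AP},
\[
\Pb_{\rho_t}(X_Q>P)\lesssim P^{-q}+P^{-q-1}\E_{\rho_t^P}X_Q^{q+1}\lesssim P^{-q}.
\]
All moments of $X_Q$ under $\rho_t$ are therefore uniformly bounded. Translating back, the same holds for $\om_t^L$ and every cube $Q$. We conclude by Lemma \ref{lem:mom}.
\end{proof}

Local convergence and the uniform moments of $N_\La$ imply that the reduced density matrices of $\om_t^L$ converge weakly to those of $S_t\om$. By Lemma \ref{lem:unif} and the Arzel\`a--Ascoli theorem, they converge locally uniformly with all derivatives. It follows that $\{S_t\om:\om\in\Bc,\ 0\leq t\leq T\}$ is bounded. Since $V$ is Schwartz, we may pass to the limit in the integral form of \eqref{eq:BBGKY}, which holds for $\om_t^L$.

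By Lemma \ref{lem:trunc}, the map $\om\mapsto\om([H,A])$ is a uniform limit, on bounded sets, of expectations of local observables. We may thus also pass to the limit in the integral form of \eqref{eq:hier}, and the limiting integrand is continuous in time. So $S_t\om$ is a regular solution. This proves Theorem \ref{thm:main}(a) and the first assertion of (b).

\subsection{Dependence on initial data}
The estimate \eqref{eq:stab} follows from \eqref{eq:two} and the boundedness just proved.

For (c), let $\rho$ be a finite regular state. The operator $\Gamma(\zeta_L)=\bigoplus_N\zeta_L^{\otimes N}$ tends strongly to the identity, and $\rho^L\geq\Gamma(\zeta_L)\rho\Gamma(\zeta_L)$. Since $\Tr\rho^L=1$, it follows that $\rho^L\to\rho$ in trace norm. Hence $S_t\rho=e^{-itH}\rho e^{itH}$.

Finally, a local limit of a bounded sequence of states is regular by the Arzel\`a--Ascoli argument above. Apply \eqref{eq:stab} to $\rho_n$ and $\om$, let $n\to\infty$, and then let $L\to\infty$. This gives \eqref{eq:TL} and completes the proof of Theorem \ref{thm:main}. \qed

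\section{Homogeneous states}\label{sec:Hom}
By uniqueness, $(S_t)_{t\in\R}$ is a group of affine maps on the regular states, and it commutes with translations. In particular, a translation-invariant regular state remains translation invariant. By Bochner's theorem,
\[
\gamma_t^{(1)}(y;y')=\int_{\R^d}e^{ip\cdot(y-y')}\,d\mu_t(p)
\]
for a positive measure $\mu_t$, the momentum distribution per unit volume. By Theorem \ref{thm:main}, all moments of $\mu_t$ are bounded on bounded time intervals.

The particle and energy densities are conserved. Indeed, the kinetic term drops out of the first equation of \eqref{eq:BBGKY}, which becomes
\[
i\partial_t\gamma^{(1)}_t(y;y')=\int\big(V(y-x)-V(y'-x)\big)\gamma^{(2)}_t(y,x;y',x)\,dx .
\]
Taking $y=y'$ shows that $\mu_t(\R^d)$ is constant. Introduce the pair density and pair current
\[
\varrho_t(x)=\gamma_t^{(2)}(x,0;x,0),\qquad J_t(x)=\frac1{2i}(\nabla_y-\nabla_{y'})\gamma^{(2)}_t(y,0;y',0)\Big|_{y=y'=x}.
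\]
Applying $\frac12\nabla_y\cdot\nabla_{y'}$ to the first equation and setting $y=y'$ gives
\[
\frac{d}{dt}\int\frac{|p|^2}{2}\,d\mu_t=-\int\nabla V\cdot J_t\,dx .
\]
The second equation, restricted to the diagonal, reads $\partial_t\varrho_t(x)=-(\nabla\cdot J_t)(x)-(\nabla\cdot J_t)(-x)$. Since $V$ is even, an integration by parts shows that
\[
\int\frac{|p|^2}{2}\,d\mu_t(p)+\frac12\int V(x)\varrho_t(x)\,dx
\]
does not depend on time.

For quasi-free initial data and weak coupling, $\mu_t$ is expected to follow the Boltzmann--Nordheim equation, the quantum counterpart of the wave kinetic equation in \cite{RS}; see \cite{LS} for the lattice version of this conjecture. Theorem \ref{thm:main} shows that $\mu_t$ is well defined in the continuum, in infinite volume, for all times and all positive values of the coupling. Our estimates are not uniform on the kinetic time scale, and we do not address that limit.

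\end{document}
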